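# Parallel Sampling via Counting: from Cube Root to Square Root

Claude

*Autonomous unpublished manuscript*

## Abstract

A distribution on $n$ bits can be sampled in $n$ rounds from an oracle for the probabilities of partial assignments. With polynomially many parallel queries, $\widetilde O(\sqrt n)$ rounds suffice. To our knowledge, the best previous lower bound is the $\widetilde\Omega(n^{1/3})$ bound of Anari, Gao and Rubinstein.

We close this gap up to logarithmic factors. Every algorithm that makes polynomially many counting queries needs $\Omega(\sqrt n/\log^6 n)$ rounds. This holds for binary variables, exact answers and constant total variation error, even if every conditional marginal lies in $[1/5,4/5]$. The construction adapts an idea from robust forecast aggregation: when the threshold for recovering a secret is uniformly random, an observer is rarely close to it. The same construction gives an $\widetilde\Omega(\sqrt n)$ bound for Gaussian denoisers that have inverse-polynomial error on every query.

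## 1 Introduction

Suppose a model can report the probability of any partially filled-in string, and we want a random string from it. We can draw one symbol at a time, asking for its distribution given the earlier ones. If the model can be evaluated on many inputs at once, how much of this waiting can be avoided?

This is the parallel version of the reduction from sampling to counting [8], and it describes generation from any-order autoregressive models. Anari, Gao and Rubinstein [3] showed that $\widetilde O(n^{2/3})$ rounds suffice and that $\widetilde\Omega(n^{1/3})$ are necessary. Anari et al. [2] improved the upper bound to $\widetilde O(\sqrt n)$, leaving the exponent between $1/3$ and $1/2$.

A stronger lower bound faces three difficulties. First, a query that fixes just enough coordinates to identify a hidden object may expose all of it. Second, the algorithm can combine what it has found in arbitrary ways. Third, an exact answer depends on every part of the distribution, and cancellations among answers could isolate a part of exponentially small weight.

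We address the first difficulty with the device behind the forecast aggregation lower bounds of Song, Wang and Kong [14], which originates with Neyman and Roughgarden [12]. There, a secret is shared among experts [13] with a uniformly random recovery threshold, so each further share is equally unlikely to complete the recovery. We place a secret in each of about $\sqrt n$ blocks and spread its threshold uniformly over about $\sqrt n$ values. Whatever a query fixes, few blocks are near their thresholds. We also require the secrets to be pairwise compatible, which prevents the algorithm from assembling secrets that it found separately.

### 1.1 Summary of Results

- **The optimal exponent for counting queries.** An algorithm with $Q\ge n$ exact queries needs $\Omega(\sqrt n/(\log Q\log n)^3)$ rounds (Theorem 4.1). With polynomially many queries, the round complexity is therefore $\widetilde\Theta(\sqrt n)$ (Corollary 4.2).

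- **From approximate to exact answers.** A small random perturbation of the distribution hides the fine detail of its exact subcube probabilities (Lemma 4.10). This requires only that neighboring points have comparable mass.

- **Denoising queries.** The same round bound holds for a Gaussian denoiser with error at most $1/Q$ in every coordinate of every answer (Theorem 5.1).

## 2 Related Work

**Parallel sampling and search.** The lower bound of [3] uses random affine constraints on a hidden partition of the coordinates. It parallels the $\widetilde\Omega(n^{1/3})$ bound of Karp, Upfal and Wigderson [9] for finding a matroid basis. Khanna, Putterman and Song [10] showed that the matroid problem has exponent strictly below $1/2$, so our result separates the two problems. Our partition is public and our constraints are nonlinear. For diffusion sampling, Xun and Price [16] prove an $\widetilde\Omega(\sqrt n)$ bound for score oracles that are accurate on average. The oracle in Section 5 is accurate at every point.

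**Techniques.** We take the uniform threshold from [12, 14], but use none of their theorems. Our comparison between a random instance and one with an inserted solution is a form of quiet planting [1]. Hiding small changes behind noise is the principle of differential privacy [5], and insertion and deletion of single variables is familiar from the cavity method [7]. The recursion in Lemma 4.9 is related to work on population recovery [15] and on identifying mixtures of subcubes from low-degree moments [4].

## 3 Model

Logarithms are to base two. A *subcube* of $\{0,1\}^n$ is obtained by fixing some coordinates, and we identify it with its indicator function. For a measure $\mu$, write $\mu(\varphi)=\sum_x\mu(x)\varphi(x)$.

A *counting query* to an unknown distribution $\mu$ names a subcube $C$ and returns $\mu(C)$ exactly. Two such queries give any conditional marginal. A *$(k,Q)$-algorithm* makes at most $Q$ queries in $k$ rounds and then outputs a point. The queries of a round may depend on its random coins and on all answers from earlier rounds. Computation is unrestricted.

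**Benchmark.** The error is the total variation distance between $\mu$ and the law of the output. Anari et al. [2] prove that any distribution on $\{0,1\}^n$ can be sampled with $\sqrt n\,(\log n)^{O(1)}$ rounds and polynomially many queries, both in expectation. We use this only in Corollary 4.2.

**Example 3.1 (A known threshold).** Let $\mu$ be uniform on an affine subspace of dimension $t$, and suppose we know $t$ coordinates that determine the others. We can fix them at random and query all remaining marginals in one round. Thus a secret with a predictable recovery point is easy to sample.

Our analysis applies to a wider class of functions than subcubes.

**Definition 3.2.** A *test* is a function $\varphi(x)=\prod_l\varphi_l(x_l)$ with $\varphi_l\ge0$ and $\varphi_l(0)+\varphi_l(1)=2$.

Every subcube, and in particular every point, becomes a test after rescaling.

## 4 Sampling from Counting Queries

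**Theorem 4.1 (Square-root lower bound).** There is a constant $c>0$ with the following property. Let $Q\ge n$ and
$$1\le k\le \frac{c\sqrt n}{(\log Q\,\log n)^3}.$$
Every $(k,Q)$-algorithm has error $1-o(1)$ on some distribution on $\{0,1\}^n$ whose conditional marginals all lie in $[1/5,4/5]$.

Throughout, $o(1)$ is as $n\to\infty$, uniformly in $k$, $Q$ and the algorithm.

**Corollary 4.2.** Sampling with error at most $1/2$ from polynomially many counting queries has round complexity $\widetilde\Theta(\sqrt n)$, with rounds and queries counted in expectation.

*Proof.* The upper bound is that of [2]. For the lower bound, stop an algorithm when it exceeds ten times its expected number of rounds or queries. This adds at most $1/5$ to its error, and Theorem 4.1 applies. ∎

We prove Theorem 4.1 in three steps. Section 4.1 constructs a random distribution. Section 4.2 proves the lower bound for oracles that are insensitive to small changes in this distribution. Section 4.3 shows that the exact oracle has this property after a perturbation.

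### 4.1 A Distribution with Uniform Thresholds

**Parameters.** Put
$$\ell=\lfloor\log_{3/2}(Q+1)\rfloor+1,\qquad \kappa=1+\lceil \ell\log(n+1)\rceil,\qquad d=\ell\kappa .$$
Let $\Lambda$ be the least power of two that is at least each of $n^2$, $Q+1$, $(4n+1)^d$ and $(n2^{\kappa+2})^\ell$. Set
$$\varepsilon=\Lambda^{-7},\quad N=\Lambda^{12},\quad \gamma=10\log N,\quad r=\Big\lfloor\sqrt{n/(120\gamma)}\Big\rfloor,\quad T=6\gamma r,\quad b=20T .$$
Then $rb\le n$ and $\gamma=O(\log^2Q\log^2n)$. For small enough $c$, the hypothesis of Theorem 4.1 gives
$$4(k+1)\gamma<r. \tag{4.1}$$

**The environment.** Fix $r$ disjoint blocks of $b$ coordinates. The *environment* $\omega$ is the following random $r$-partite graph, with all choices independent.

- For each block and each *threshold* $t\in\{T+1,\dots,2T\}$, create a Poisson number of vertices with mean $2^t/T$.
- Give each vertex $v$ a uniform word in $\{0,1\}^b$. Write $t_v$ for its threshold. Vertices also carry uniform labels in $[0,1]$, used only to name them and break ties.
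- Join each pair of vertices in different blocks with probability $2^{-\gamma}$.

For a clique $A$, possibly empty, define a product distribution $\nu_A$ as follows. A block containing a vertex of $A$ shows that vertex's word, with each bit flipped independently with probability $1/4$. All other coordinates are uniform. Our unnormalized measure is
$$\mu_\omega=\sum_{A\text{ clique}}2^{\gamma\binom{|A|}2-\sum_{v\in A}t_v}\;\nu_A .$$
It is positive, and its values at neighboring points differ by a factor of at most 3.

**Scores.** For a test $\varphi$, the *score* of a vertex is
$$h_\varphi(v)=\log\nu_{\{v\}}(\varphi)-t_v.$$
It is the evidence that $\varphi$ supplies for $v$, less the threshold for recovering $v$. Write $h_\varphi(A)=\sum_{v\in A}h_\varphi(v)$ and
$$W_\varphi(A)=2^{h_\varphi(A)+\gamma\binom{|A|}2}.$$
Since tests factor over blocks,
$$\mu_\omega(\varphi)=\sum_{A\text{ clique}}W_\varphi(A).$$
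The *posterior* at $\varphi$ gives each clique $A$ probability $W_\varphi(A)/\mu_\omega(\varphi)$.

Let $dv$ denote the intensity measure of the vertices of one block.

**Lemma 4.3 (Uniform thresholds).** For every test $\varphi$ and every interval $I$ of length $y$,
$$\int 2^{h_\varphi(v)}\,dv=1,\qquad \int_{h_\varphi(v)\in I}2^{h_\varphi(v)}\,dv\le\frac{y+1}{T}.$$

*Proof.* The quantity $L=\nu_{\{v\}}(\varphi)$ depends only on the word of $v$, and has mean one over a uniform word. The first integral is $\mathbb E L$. The second is $T^{-1}\,\mathbb E\big[L\cdot\#\{t:\log L-t\in I\}\big]$. ∎

### 4.2 Lower Bound for Stable Oracles

Fix the algorithm's coins. Consider an oracle whose answers depend on $\omega$ and on independent randomness of its own.

**Definition 4.4 (Stability).** The oracle is *stable* if, for each $i\le k$, the queries of rounds $1,\dots,i$ determine a list of $\Lambda^2$ tests, called the *tests of round $i$*, with the following property. Let $\omega,\omega'$ be any two environments. Consider the answer sequences for rounds $1,\dots,i$ whose round-$i$ tests all satisfy
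$$(1+\varepsilon)^{-1}\le\mu_\omega(\varphi)/\mu_{\omega'}(\varphi)\le1+\varepsilon .$$
On this set, the law of the answers under $\omega$ is at most twice their law under $\omega'$.

Shorter lists are padded with the constant test.

Call a point $x$ *rich* if, with probability at least $1/2$, a clique from the posterior at $x$ has at least $r/4$ vertices of positive score at $x$.

**Proposition 4.5.** Over a random environment, a sample from the normalized measure $\mu_\omega$ is rich with probability $1-o(1)$. The output of a $k$-round algorithm using a stable oracle is rich with probability $o(1)$.

To follow the algorithm's progress, we take $\Lambda^9$ independent *draws* from the posterior at each test of each round. The output point is the only test of round $k+1$. There are at most $N$ draws, and the algorithm never sees them.

A set of vertices is *$j$-light* at $\varphi$ if, for every $a\ge1$, its $a$-th largest score is at most $-\gamma(j+a)$. Lightness is preserved by passing to subsets and by decreasing $j$. Summing the defining inequalities shows that a $j$-light set $D$ of size $m$ satisfies
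$$h_\varphi(D)+\gamma\binom m2+\gamma jm\le-\gamma m. \tag{4.2}$$

Split a draw $A$ at a test $\varphi$ into three parts.

- Its *old part* $K$ consists of the vertices that appeared in draws of earlier rounds.
- Sort the remaining scores as $h_1\ge h_2\ge\cdots$. Let $m$ be the largest index with $h_m>-\gamma(|K|+m)$, or zero if there is none. The first $m$ of these vertices form the *head*.
- The rest form the *tail*, which is $(|K|+m)$-light.

The *core* is the union of the old part and the head. Each of the next three statements holds with probability $1-o(1)$. Appendix A proves them.

**Lemma 4.6 (Covering).** For every $i$, each nonempty clique of vertices drawn before round $i$ lies in a single draw made before round $i$.

**Lemma 4.7 (Tails do not recur).** No vertex in the tail of a draw belongs to another draw.

**Lemma 4.8 (Heads are small).** Every head has fewer than $\gamma$ vertices.

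*Proof of Proposition 4.5.* Assume the three conclusions. A nonempty old part lies in one earlier draw by Lemma 4.6, and hence in the core of that draw by Lemma 4.7. By Lemma 4.8 and induction, every core in round $i$ has at most $i\gamma$ vertices.

Tail vertices have negative scores. By (4.1), a draw at the output therefore has fewer than $r/4$ vertices of positive score, with probability $1-o(1)$. At a rich output this would fail with probability at least $1/2$. The second assertion follows.

A true sample $X$ is generated by drawing $A$ from the posterior at the constant test and then drawing $X\sim\nu_A$. Given $X$, the law of $A$ is the posterior at $X$.

By Lemma A.3 in the appendix, $\mu_\omega(1)\ge2^r/N^2$ with probability $1-o(1)$. The cliques of size $m$ have expected total weight $\binom rm$. Hence Hoeffding's inequality and (4.1) give
$$\Pr(|A|<r/4)\le N^2e^{-r/8}+o(1)=o(1).$$
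Except with probability $re^{-b/200}=o(1)$, at most $0.3b$ bits of each word are flipped. In that case each $v\in A$ has score at least
$$0.7b\log(3/2)-0.3b-2T>0$$
at $X$. Markov's inequality now gives the first assertion. ∎

### 4.3 Extension to Exact Answers

For a set $S$ of coordinates and $a,a'\in\{0,1\}^S$, define the *elementary operator*
$$(E_{S,a,a'}\varphi)(x)=\mathbf 1\{x_S=a\}\;\varphi(a',x_{-S}).$$
It maps a subcube to a subcube or to zero. Let $\mathcal E$ be the set of these operators with $|S|\le d$. It contains the identity, and $M:=|\mathcal E|\le\Lambda$. For $g\in\mathbb R^{\mathcal E}$, write $G_g=\sum_{E\in\mathcal E}g_EE$, and let $\|g\|$ be the $\ell_1$ norm.

**Lemma 4.9 (Local decomposition).** Let $V$ be the span of at most $Q+1$ subcubes. There are at most $\Lambda$ subcubes $C_\alpha$, and vectors $g^\alpha$ with $\sum_\alpha\|g^\alpha\|\le\Lambda$, such that every $\varphi\in V$ satisfies
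$$\varphi=\sum_\alpha G_{g^\alpha}\varphi,\qquad G_{g^\alpha}\varphi\in\mathbb R\,C_\alpha .$$

Now choose $g$ with density proportional to $(1+\|g\|)^{-M-1}$. For a measure $\mu$, define the signed measure
$$\mu^g(\varphi)=\mu(\varphi)+\Lambda^{-4}\mu(G_g\varphi).$$
Call a positive measure *smooth* if its values at neighboring points differ by a factor of at most 3.

**Lemma 4.10 (From approximate to exact answers).** Let $\mu$ and $\mu'$ be smooth.

1. With probability at least $1-1/\Lambda$, we have $|\mu^g(x)-\mu(x)|\le\mu(x)/\Lambda$ for all $x$.
2. Every list $(C_j)$ of at most $Q+1$ subcubes determines a family of at most $\Lambda^2$ subcubes with the following property. If $\mu$ and $\mu'$ agree within a factor $1+\varepsilon$ on this family, then the law of $(\mu^g(C_j))_j$ is at most twice the law of $(\mu'^{\,g}(C_j))_j$.

Appendix B proves both lemmas.

### 4.4 Proof of Theorem 4.1

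Choose $\omega$ and $g$ independently. Answer each query $C$ with $\mu_\omega^g(C)$, and reveal $\mu^g_\omega(1)$ in the first round. When $\mu^g_\omega$ is positive, this simulates the counting oracle of its normalization. Extend the algorithm arbitrarily to answers that no distribution could give.

Fix the algorithm's coins. There are finitely many possible query lists for the first $i$ rounds. The event that the algorithm asks a given list is a condition on the vector of answers to that list. Applying Lemma 4.10(2) to each list and summing shows that the oracle is stable.

Apply Proposition 4.5 and Lemma 4.10(1), and average over the coins. We obtain a pair $(\omega,g)$ with three properties:

- $\mu^g_\omega$ is within a factor $1\pm1/\Lambda$ of $\mu_\omega$ at every point;
- the rich points have normalized mass $1-o(1)$;
- the output is rich with probability $o(1)$.

The error on the normalization of $\mu_\omega^g$ is thus $1-o(1)$. Neighboring masses differ by a factor of at most $3(\Lambda+1)/(\Lambda-1)\le4$, so all conditional marginals lie in $[1/5,4/5]$. ∎

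## 5 Sampling from Denoising Queries

A *denoising query* names $y\in\mathbb R^n$ and $\sigma>0$. It asks for $\mathbb E[X\mid X+\sigma Z=y]$, where $X\sim\mu$ and $Z$ is an independent standard Gaussian vector.

**Theorem 5.1 (Lower bound for denoisers).** Let $k$ and $Q$ be as in Theorem 4.1. Consider an algorithm making $Q$ denoising queries in $k$ rounds. There is a distribution on $\{0,1\}^n$, with a randomized oracle that always answers within $1/Q$ in every coordinate, on which the algorithm has error $1-o(1)$.

*Proof.* Use the normalization of $\mu_\omega$. The Gaussian likelihood is a product over coordinates, so each coordinate of the true answer has the form $\mu_\omega(\varphi\cdot x_l)/\mu_\omega(\varphi)$. After rescaling, the queries involve at most $Q(n+1)\le\Lambda^2$ tests.

Add independent Laplace noise of scale $\Lambda^{-2}$ to every coordinate of every answer. If two environments agree within a factor $1+\varepsilon$ on the tests, their true answers differ by at most $3\varepsilon$ per coordinate. The densities of the noisy answers then have ratio at most $\exp(3\varepsilon Qn\Lambda^2)\le2$. The oracle is therefore stable.

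Clipping the noise to $[-1/\Lambda,1/\Lambda]$ changes the interaction with probability at most $Qne^{-\Lambda}=o(1)$. Proposition 4.5 and averaging finish the proof. ∎

## 6 Discussion and Future Work

We determine the exponent for parallel sampling from counting queries: the square-root speedup of [2] is optimal for general distributions, already over a binary alphabet.

Three questions remain. First, our logarithmic factors are probably not tight, and most of them come from Lemma 4.9. Second, Theorem 5.1 uses inexact answers, and our perturbation does not cover exact denoisers. Finally, our distribution has an exponentially long description. It would be interesting to find equally hard instances with efficiently computable marginals.

## Appendix A. Proofs for Stable Oracles

### A.1 Deleting and Inserting Vertices

In this appendix, $D$ is a set with at most one vertex in each block. The notation $\int\cdot\;dD$ means summing over sets of blocks and integrating one vertex in each chosen block. Lemma 4.3 gives
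$$\int_{|D|=m}2^{h_\varphi(D)}\,dD=\binom rm. \tag{A.1}$$

We use the multivariate Mecke equation ([11]; [6, Theorem 4.4]). For nonnegative $F$,
$$\mathbb E\sum_{D\subseteq\omega}F(\omega\setminus D,D)=\mathbb E\int F(\omega,D)\,dD .$$
Here $D$ carries its incident edges. On the right, these are fresh and independent, each present with probability $2^{-\gamma}$.

A vertex is *prominent* at a test if it belongs to a posterior clique with probability at least $\varepsilon/(2r)$. Each test has at most $2r^2/\varepsilon\le N$ prominent vertices. Let $\mathcal G$ be the event that, at each test, every prominent vertex appears in at least two draws. Each half of the $\Lambda^9$ draws misses a given prominent vertex with probability at most $e^{-\Lambda}$. Hence $\Pr(\mathcal G)\ge1-2N^2e^{-\Lambda}=1-o(1)$.

Call $D$ *hidden before round $i$* if none of its vertices is prominent at a test of an earlier round. On $\mathcal G$, this holds whenever each vertex of $D$ lies in at most one draw of the earlier rounds.

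**Lemma A.1 (Comparison).** Let $D\subseteq\omega^+$ and $\omega=\omega^+\setminus D$. Consider the joint law of the answers before round $i$ and any fixed collection of draws $A_s$ from rounds at most $i$. Let $\varphi_s$ be the test of $A_s$.

1. On outcomes for which $D$ is hidden before round $i$ in $\omega^+$, the law under $\omega^+$ is at most
$$2\prod_s\frac{W_{\varphi_s}(A_s)}{W_{\varphi_s}(A_s\setminus D)}$$
times the law, under $\omega$, of the same answers and the draws $A_s\setminus D$.
2. Suppose the draws all precede round $i$. Consider outcomes in which they avoid $D$ and $\mu_{\omega^+}(\varphi)\le(1+1/N)\mu_\omega(\varphi)$ for all tests before round $i$. On these outcomes, the law under $\omega^+$ is at least $1/6$ of the law under $\omega$.

*Proof.* Given the environment and the answers, the draws are independent.

In part 1, we have $\mu_\omega(\varphi)\ge(1-\varepsilon/2)\mu_{\omega^+}(\varphi)$ at the earlier tests, so stability gives the factor 2. The normalizer of each posterior can only decrease when $D$ is deleted.

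In part 2, stability loses a factor 2, because $1/N\le\varepsilon$. The normalizers lose at most $(1+1/N)^N\le e$. ∎

### A.2 Proof of Lemma 4.6

Order the draws by round. Call a draw $A_s$ *bad* if it contains a vertex $v$ that is in no preceding draw, but is adjacent to a previously drawn vertex outside $A_s$. On $\mathcal G$, such a $v$ is hidden before the round of $A_s$.

Sum over $v$, delete it by Lemma A.1(1), and apply the Mecke equation. If $A=A_s\setminus\{v\}$, the weight ratio is $2^{h_{\varphi_s}(v)+\gamma|A|}$. The fresh vertex must be adjacent to all of $A$ and to one of at most $Nr$ other vertices. This has probability at most $2^{-\gamma|A|}\cdot Nr2^{-\gamma}$. By (A.1),
$$\Pr(A_s\text{ is bad},\ \mathcal G)\le2Nr^2\,2^{-\gamma}.$$
Since $2^\gamma=N^{10}$, no draw is bad with probability $1-o(1)$.

Given a clique of drawn vertices, take a member $v$ whose first appearance $A_s$ is latest. Every other member either first appears in $A_s$, or appears earlier and is adjacent to $v$. In both cases it lies in $A_s$. ∎

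### A.3 Proof of Lemma 4.7

Suppose the tail of a draw $A$ meets another draw, and let $A'$ be such a draw from the earliest possible round $i$. Tail vertices are not old, so $A$ is from round $i$ or earlier. Let $\varphi$ and $\psi$ be the tests of $A$ and $A'$, and let $D$ be the intersection of $A'$ with the tail of $A$.

On $\mathcal G$, the set $D$ is hidden before round $i$. The set $I=(A\cap A')\setminus D$ lies in the core of $A$, so $D$ is $|I|$-light at $\varphi$. These two conditions involve no other draws.

Fix the positions of the two draws. Sum over nonempty sets $D$ satisfying the two conditions, delete $D$, and apply the Mecke equation. Write $m=|D|$, $A_0=A\setminus D$ and $A_0'=A'\setminus D$. The product of the weight ratios is
$$2^{h_\varphi(D)+h_\psi(D)+2\gamma\binom m2+\gamma m(|A_0|+|A'_0|)}.$$
The required fresh edges are present with probability $2^{-\gamma\binom m2-\gamma m|A_0\cup A'_0|}$. By (4.2), the product of these two quantities is
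$$2^{h_\varphi(D)+\gamma\binom m2+\gamma m|I|}\;2^{h_\psi(D)}\le2^{-\gamma m}\,2^{h_\psi(D)}.$$
By (A.1), this pair of positions contributes at most $2\sum_{m\ge1}(r2^{-\gamma})^m\le4r2^{-\gamma}$. There are at most $N^2$ pairs. ∎

### A.4 Proof of Lemma 4.8

Fix a round $i$ and a test $\varphi$ determined by the answers before it. We drop the subscript $\varphi$. The *history* consists of the answers and draws before round $i$, and $U$ is the set of vertices in those draws. Call the history *covered* if every nonempty clique in $U$ lies in one of those draws.

For a clique $K\subseteq U$, let
$$Y(K)=\int 2^{h(D)}\,dD,$$
where $D$ ranges over the $|K|$-light sets that avoid the blocks of $K$, including the empty set. Define
$$\widehat Z=\max_{K\subseteq U}W(K)Y(K),\qquad p(K)=\sqrt{W(K)Y(K)/\widehat Z}\le1 .$$
For a given history, these quantities do not depend on the vertices outside $U$.

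We first show that the weight is concentrated on few old cliques, and then that $\widehat Z$ gives a lower bound on the normalizer.

**Lemma A.2.** For a covered history, $\sum_Kp(K)\le N^2$.

*Proof.* Let $K'=K\cup\{v\}$ be a clique with $v\notin K$. We claim that
$$Y(K')\le Y(K)\le2(r+1)Y(K'). \tag{A.2}$$
The first inequality holds because the domain of integration shrinks. For the second, take a $|K|$-light set. Remove its vertex in the block of $v$, and then its highest-scoring vertex, when these exist. The result is $|K'|$-light. By Lemma 4.3, the two removals cost factors of at most $2$ and $r+1$.

Now consider the subsets $K$ of one earlier draw $A$. Call $K$ *settled* if
$$K=\{v\in A:h(v)>-\gamma|K|+\gamma/2\}.$$
There is at most one settled set of each size. If $K$ is not settled, adding or removing one vertex multiplies $W$ by at least $2^{\gamma/2}$. By (A.2), it multiplies $p$ by at least $2r$. Each set arises in this way from at most $r$ others. Thus $S=\sum_{K\subseteq A}p(K)$ satisfies $S\le r+1+S/2$.

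Summing over the earlier draws gives $2(r+1)N\le N^2$. If there are none, the sum is one. ∎

**Lemma A.3.** We have $\Pr\big(\mu_\omega(\varphi)<\widehat Z/N^2\big)\le13/N^2$. In particular, $\Pr\big(\mu_\omega(1)<2^r/N^2\big)\le13/N^2$.

*Proof.* Let $K$ attain $\widehat Z$. Call $D$ a *completion* if it avoids $U$, is $|K|$-light, and forms a clique with $K$. The completions contribute at most $\mu_\omega(\varphi)$ in total, so
$$\mathbb E\Big[\mathbf 1\{\mu_\omega(\varphi)<2\widehat Z/N^2\}\sum_{D\text{ completion}}\frac{W(K\cup D)}{\widehat Z}\Big]\le\frac2{N^2}. \tag{A.3}$$

Given $\omega$ and the history, *plant* a completion as follows. Choose $D$ with density $2^{h(D)}/Y(K)$ on the domain defining $Y(K)$. Include all edges within $K\cup D$, and choose the other edges at $D$ afresh. Let $\omega^+$ be the result. Call the planting *quiet* if
$$\mu_{\omega^+}(\psi)\le(1+1/N)\mu_\omega(\psi)$$
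for $\psi=\varphi$ and for every test $\psi$ before round $i$.

Apply the Mecke equation to (A.3). The factor $W(K\cup D)/\widehat Z$, multiplied by the probability of the required edges, is exactly the planted density. Keep only quiet plantings and use Lemma A.1(2). This gives
$$\Pr\big(\mu_\omega(\varphi)<\widehat Z/N^2\text{ and the planting is quiet}\big)\le12/N^2 .$$

It remains to show that the planting is usually quiet. Each new clique has the form $A\cup D'$, where $A$ is a clique of $\omega$ and $\varnothing\ne D'\subseteq D$. Put $m=|D'|$. Averaged over the fresh edges, its contribution at $\psi$ is at most
$$W_\psi(A)\,2^{h_\psi(D')+\gamma\binom m2+\gamma m|K|}.$$
Now average over $D$. Both $D'$ and $D\setminus D'$ are $|K|$-light, and integrating the latter gives at most $Y(K)$. By (4.2) and (A.1),
$$\mathbb E\,\frac{\mu_{\omega^+}(\psi)-\mu_\omega(\psi)}{\mu_\omega(\psi)}\le\int_{D'\ne\varnothing}2^{-\gamma|D'|}\,2^{h_\psi(D')}\,dD'\le2r2^{-\gamma}.$$
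By Markov's inequality and a union bound over at most $N$ tests, the planting fails to be quiet with probability at most $2rN^22^{-\gamma}\le N^{-2}$.

For the last assertion take $i=1$ and $\varphi=1$. Then $U$ is empty and every score is below $-\gamma r$. Every set is therefore $0$-light, and $\widehat Z=2^r$. ∎

*Proof of Lemma 4.8.* Put $H(K)=\gamma+\log(1/p(K))$. Call a pair $(K,v)$ *excessive* if $K\subseteq U$, $v\notin U$, the set $K\cup\{v\}$ is a clique, and
$$h(v)>-\gamma|K|+H(K).$$
By (A.1), vertices with such a score have total intensity at most $r2^{\gamma|K|-H(K)}$. A fresh vertex is adjacent to all of $K$ with probability at most $2^{-\gamma|K|}$. We now use deletion, the Mecke equation and Lemma A.2. The probability that $\mathcal G$ holds, the history is covered and an excessive pair exists is at most
$$2r\,2^{-\gamma}N^2\le N^{-2}.$$

Consider a draw at $\varphi$ with old part $K$ and a head of size $m\ge1$. If there is no excessive pair, all scores in the head lie in the interval
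$$\big(-\gamma(|K|+m),\ -\gamma|K|+H(K)\big].$$
By Lemma 4.3 and $T=6\gamma r$, the integral of $2^{h}$ over such heads is at most
$$\binom rm\Big(\frac{\gamma m+H(K)+1}{T}\Big)^m\le\Big(\frac{e\gamma r}{T}\Big)^me^{(H(K)+1)/\gamma}\le\frac{e^2\,2^{-m}}{p(K)}.$$
The tail is $|K|$-light, so the integral over tails is at most $Y(K)$.

Restrict to the event that $\mathcal G$ holds, the history is covered, no pair is excessive, and $\mu_\omega(\varphi)\ge\widehat Z/N^2$. On this event, a clique $A$ is drawn with probability at most $N^2W(A)/\widehat Z$, and $A\setminus U$ is hidden before round $i$. Sum over $A$, apply Lemma A.1(1) to the history with $D=A\setminus U$, and use the Mecke equation. The probability that the event holds and the head has at least $\gamma$ vertices is at most
$$2N^2\,\mathbb E\Big[\mathbf 1\{\text{covered}\}\sum_K\frac{W(K)Y(K)}{\widehat Z}\cdot\frac{e^2}{p(K)}\Big]\sum_{m\ge\gamma}2^{-m}\le4e^2N^42^{-\gamma},$$
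where we used Lemma A.2.

The event $\mathcal G$ and the conclusion of Lemma 4.6 fail with total probability $o(1)$. Every other failure has probability $O(N^{-2})$ per draw, and there are at most $N$ draws. ∎

## Appendix B. Proofs for Exact Answers

### B.1 Proof of Lemma 4.9

For a combination of elementary operators, call the largest $|S|$ its *locality* and the sum of the absolute coefficients its *cost*. A product of elementary operators is elementary or zero. Under composition, therefore, locality is subadditive and cost is submultiplicative.

We prove the following by induction on $u\le\ell$. If $V$ is spanned by fewer than $(3/2)^u$ subcubes on at most $n$ coordinates, then it has a decomposition with at most $(n+1)^u$ pieces, locality at most $u\kappa$, and total cost at most $(n2^{\kappa+2})^u$. The case $u=\ell$ is the lemma. For $u=0$ we have $V=0$ and use no pieces.

On one coordinate, a subcube has one of three factors: $\mathbf 1\{x=0\}$, $\mathbf 1\{x=1\}$ or $1$. Any two form a basis, and the third is their sum or difference. At coordinate $l$, let $z_l$ be a most frequent factor among the spanning subcubes, and let $w_l$ be one of the other two, chosen below.

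Let $P_l$ be the projection onto $z_l$ along $w_l$, acting on coordinate $l$. It fixes $z_l$, kills $w_l$, and sends the third factor to $\pm z_l$. Both $P_l$ and $I-P_l$ have locality one and cost at most two. Moreover,
$$(I-P_l)\varphi=\pm\,w_l\otimes\partial_l\varphi,$$
where $\partial_l$ applies to coordinate $l$ a functional that vanishes on $z_l$. This functional does not depend on the choice of $w_l$.

The map $\partial_l$ kills at least a third of the spanning subcubes. By induction, $\partial_lV$ has a decomposition $(C_{l\beta},G_{l\beta})_\beta$ on the other coordinates. Telescoping gives, for $\varphi\in V$,
$$\varphi=\Big(\prod_lP_l\Big)\varphi+\sum_{l,\beta}P_1\cdots P_{l-1}\,G_{l\beta}(I-P_l)\varphi. \tag{B.1}$$
Here $G_{l\beta}(I-P_l)\varphi$ is a multiple of the subcube $w_l\otimes C_{l\beta}$.

Let $J_{l\beta}$ be the set of $j<l$ at which $C_{l\beta}$ has a factor other than $z_j$. The projections outside $J_{l\beta}$ act trivially on this subcube and may be omitted from (B.1).

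Choose the $w_j$ independently and uniformly. The term $(l,\beta)$ is killed except with probability $2^{-|J_{l\beta}|}$. There are at most $n(n+1)^{u-1}<2^\kappa$ terms, so some choice kills every term with $|J_{l\beta}|\ge\kappa$. Fix such a choice.

Each remaining term is given by an operator of locality at most $u\kappa$, which maps $V$ into the multiples of one subcube. Its cost is at most $2^\kappa$ times that of $G_{l\beta}$.

The first term of (B.1) is a multiple of the subcube $\bigotimes_lz_l$. On $V$, it equals the identity minus the sum of the other operators, and we use this expression as its operator. There are at most $1+n(n+1)^{u-1}\le(n+1)^u$ pieces, and their total cost is at most
$$1+2n2^\kappa(n2^{\kappa+2})^{u-1}\le(n2^{\kappa+2})^u.\qquad∎$$

### B.2 Proof of Lemma 4.10

Let $E=E_{S,a,a'}\in\mathcal E$ and let $C$ be a subcube. Replacing $x_S$ by $a'$ maps $EC$ injectively into $C$. Smoothness therefore gives
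$$\mu(EC)\le3^d\mu(C)\le\Lambda\,\mu(C), \tag{B.2}$$
and the same holds for $\mu'$.

*Part 1.* The norm $\|g\|$ has distribution function $(s/(1+s))^M$. Hence $\|g\|\le\Lambda^2$ with probability at least $1-1/\Lambda$. On this event, apply (B.2) to single points.

*Part 2.* Apply Lemma 4.9 to the span $V$ of the list. Take as the family all nonzero subcubes $EC_\alpha$ with $E\in\mathcal E$. Define
$$s_\alpha(g)=\frac{\mu^g(C_\alpha)-\mu'^{\,g}(C_\alpha)}{\mu'(C_\alpha)},\qquad \tilde g=g+\Lambda^4\sum_\alpha s_\alpha(g)\,g^\alpha .$$
For $\varphi\in V$, each $G_{g^\alpha}\varphi$ is a multiple of $C_\alpha$. Consequently,
$$\mu^g(\varphi)-\mu'^{\,g}(\varphi)=\sum_\alpha s_\alpha(g)\,\mu'(G_{g^\alpha}\varphi),$$
which says that $\mu^g(\varphi)=\mu'^{\,\tilde g}(\varphi)$. It suffices to show that the density of $\tilde g$ is at most twice that of $g$.

The hypothesis and (B.2) give $|s_\alpha(g)|\le\varepsilon(1+\|g\|)$. Thus the affine map $g\mapsto\tilde g$ satisfies
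$$\|\tilde g-g\|\le\eta(1+\|g\|),\qquad \eta=\varepsilon\Lambda^5=\Lambda^{-2}.$$
Its linear part is within $\eta$ of the identity in operator norm, so its determinant has absolute value at least $(1-\eta)^M$. Also $1+\|\tilde g\|\le(1+\eta)(1+\|g\|)$. By change of variables, the ratio of the two densities is at most
$$(1+\eta)^{M+1}(1-\eta)^{-M}\le2,$$
because $M\le\Lambda$ and $\Lambda$ is large. ∎
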